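\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\TM}{\mathsf T}
\newcommand{\tor}{\operatorname{Tor}}
\newcommand{\lin}{\operatorname{lin}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\first}{{\triangleright}}
\newcommand{\last}{{\triangleleft}}
\newcommand{\cell}[2]{\langle #1,#2\rangle}

\begin{document}

\title[The Koszul property is undecidable]{Quadratic Gorenstein algebras and toric rings for which the Koszul property is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

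\begin{abstract}
Let $k$ be any field. Using idealization, we show that no algorithm decides whether a quadratic, Artinian, Gorenstein $k$-algebra of regularity $3$, given by structure constants $0$ and $1$, is Koszul.

We then carry these examples over to domains. The Koszul property is undecidable for (1) arithmetically Cohen--Macaulay monomial curves, (2) normal, Gorenstein toric rings, even those of reflexive simplices, and (3) smooth, projectively normal, arithmetically Gorenstein curves over $\Q$. In particular, there are Koszul, normal, Gorenstein toric rings that are not LG-quadratic.

Finally, we construct a reflexive simplex whose toric ring is Koszul exactly when the characteristic of $k$ is not $2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field and let $R$ be a standard graded $k$-algebra. If $R$ is not Koszul, one finds this out by computing enough of the resolution of $k$ over $R$. If $R$ is Koszul, one hopes for a finite certificate, such as a Gr\"obner basis of quadrics. Much work has gone into finding classes of rings for which the question can always be settled, notably Gorenstein algebras \cite{CRV,MSS}, toric rings \cite{OH,PRS}, and coordinate rings of curves \cite{VF}. Roos \cite{Ro} gave non-Koszul algebras in six variables over which the resolution of $k$ is linear for arbitrarily many steps, and McCullough and Seceleanu \cite{MS} made his examples Gorenstein. These families depend on an integer coefficient and require characteristic $0$. They rule out a test whose length depends only on the number of variables, but they do not rule out an algorithm.

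The closest earlier result is due to Anick \cite{An}, who encoded Diophantine equations in the coefficients of quadratic algebras. For Artinian algebras over $\Q$, undecidability of the Koszul property should be regarded as a consequence of his work. Over a finite field, and for toric rings, such coefficients are not available. In these settings there are only finitely many quadratic algebras in a given number of variables, so a test of bounded length does exist. Our first result, in Section~\ref{s3}, is that its length cannot be computed. To a Turing machine $\TM$ we attach a quadratic, Artinian, Gorenstein algebra of regularity $3$, with structure constants $0$ and $1$, which over every field is Koszul if and only if $\TM$ does not halt.

The main results of the paper say that the same is true for very well-behaved domains. In Section~\ref{s4} we give a method for replacing certain Artinian algebras by toric rings without changing the number of linear steps in the resolution of $k$. We deduce that one cannot decide, given integers $0=a_0<\dots<a_n=d$, whether $k[s^{d-a_i}t^{a_i}: 0\le i\le n]$ is Koszul. In Section~\ref{s5} we prove undecidability for normal, Gorenstein toric rings, and then for smooth, arithmetically Gorenstein curves. Consequently no list of finitely checkable sufficient conditions accounts for all the Koszul algebras in any of these classes.

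In Section~\ref{s6} we use the same method to show that the Koszul property of a normal, Gorenstein toric ring can depend on the characteristic. Hence the intervals in a Koszul affine monoid need not be shellable.

\section{Background}\label{s2}

Throughout, $k$ is an arbitrary field. Graded algebras are connected, and they are commutative unless we say otherwise. For a module $N$ over a graded algebra $R$, with $N$ in nonnegative degrees, put
\[
\lin_R(N)=\sup\{s \mid \tor_i^R(N,k)_j=0 \text{ for all } i\le s \text{ and } j\ne i\},
\]
and put $\lin(R)=\lin_R(k)$. Thus $R$ is standard graded if $\lin(R)\ge1$, {\em quadratic} if $\lin(R)\ge 2$, and {\em Koszul} if $\lin(R)=\infty$. We call $N$ {\em linear} if $\lin_R(N)=\infty$. The graded Poincar\'e series of $N$ is $P_R^N=\sum\dim_k\tor_i^R(N,k)_j\,x^iy^j$.

The {\em idealization} $R\ltimes N(-1)$ is the ring $R\oplus N(-1)$ in which $N(-1)$ is an ideal of square zero. A quotient $Q$ of $R$ is a {\em retract} if $R\to Q$ has a section that is a map of graded algebras. We need the following known results.

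\begin{thm}\label{known}\leavevmode
\begin{enumerate}
\item {\rm(\cite{Gu})} One has $P^k_{R\ltimes N(-1)}=P_R^k/(1-xyP_R^N)$. Hence
\[\lin(R\ltimes N(-1))=\min\{\lin(R),\lin_R(N)+1\}.\]
\item {\rm(\cite{He})} If $Q$ is a retract of $R$, then $P_R^k=P_Q^kP_R^Q$. Hence
\[\lin(R)=\min\{\lin(Q),\lin_R(Q)\}.\]
\item {\rm(\cite[Chapter 3]{PP})} For associative graded algebras $T$ and $T'$, the Ext algebra of the fiber product $T\times_kT'$ is the free product of their Ext algebras. Hence $\lin(T\times_k T')=\min\{\lin(T),\lin(T')\}$.
\item {\rm(\cite[\S3.3]{Av})} If $\ell\in R_1$ is a nonzerodivisor, then $P_R^k=(1+xy)P_{R/\ell}^k$. Hence $\lin(R/\ell)=\lin(R)$.
\end{enumerate}
\end{thm}

The Segre product of graded spaces is $M\#N=\bigoplus_i M_i\otimes_k N_i$. The next lemma is the theorem of Backelin and Fr\"oberg \cite{BF} on Segre products, with a count of steps.

\begin{lem}\label{segre}
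If $Q$ and $T$ are associative graded algebras and $T$ is Koszul, then $\lin(Q\#T)\ge\lin(Q)$.
\end{lem}

\begin{proof}
We show by induction on $s\le\lin(Q)$ that $\lin_{Q\#T}(M\#N)\ge s$ whenever $\lin_Q(M)\ge s$ and $N$ is a linear $T$-module. The lemma is the case $M=N=k$.

The case $s=0$ is clear. For $s>0$, let $M'\subseteq F$ and $N'\subseteq G$ be the kernels of the minimal free covers of $M$ and $N$. The module $F\#G$ is free. The kernel of $F\#G\to M\#N$ has the submodule $M'\#G_{\ge1}$, with quotient $M_{\ge1}\#N'$. Now $\lin_Q(M'(1))\ge s-1$, and the sequence $0\to M_{\ge1}\to M\to M_0\to0$ gives $\lin_Q(M_{\ge1}(1))\ge s-1$. Likewise $N'(1)$ and $G_{\ge1}(1)$ are linear. So the induction hypothesis applies to both pieces.
\end{proof}

All our examples start from algebras of the following kind. Let $C$ be a finite set of {\em variables}, and call its two-element subsets {\em pairs}. Let $\cB$ be a family of disjoint nonempty sets of pairs, called {\em blocks}. The {\em block algebra} is
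\[
Q=k\oplus kC\oplus k\cB,\qquad
c\cdot c'=\begin{cases}\beta&\text{if }\{c,c'\}\in\beta\in\cB,\\ 0&\text{if there is no such block.}\end{cases}
\]
It is standard graded, $Q_3=0$, and every variable has square zero.

Turing machines are always started on a blank tape. No algorithm decides whether a given one halts.

\section{The Koszul property is undecidable for Gorenstein algebras of regularity 3}\label{s3}

The examples of Roos \cite{Ro} are idealizations of modules over a ring of the form $k[X,Y]/((X)^2+(Y)^2)$; see also \cite[Section 5]{MS}. A basis element in the resolution of $k$ over this ring is a pair of words. We read it as the two halves of a tape. The analogous source of undecidability in a product of two free groups goes back to Mihailova \cite{Mi}.

A {\em machine} $\cM$ consists of a triangle-free graph $\Gamma$ on a finite set $L$ of {\em letters}, a finite set $E$ of {\em states}, and a family $\cR$ of disjoint subsets of $L\times E$ of size $1$ or $2$, called {\em rules}. Let $Q_\cM$ be the block algebra with variables $L\sqcup E$ that has one block for each edge of $\Gamma$ and one for each rule. Put
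\[
U=k\langle L\rangle/(\ell\ell'+\ell'\ell \mid \ell\ell' \text{ an edge of }\Gamma).
\]

\begin{lem}\label{system}
The number $\lin(Q_\cM)$ is the least $i$ for which the equations
\begin{equation}\label{eqs}
\sum_{\ell,\,r\,:\,(\ell,e)\in r}\ell\, Z_r=0\qquad (e\in E)
\end{equation}
have a nonzero solution $(Z_r)_{r\in\cR}$ with entries in $U_i$. It is $\infty$ if there is no such $i$.
\end{lem}

\begin{proof}
Let $D$ be the quotient of $k[L]$ by all quadratic monomials other than the edges of $\Gamma$. Then $D_3=0$ and $Q_\cM=D\ltimes N(-1)$, where $N=N_0\oplus N_1=kE\oplus k\cR$. By \cite{Fr}, $D$ is Koszul with quadratic dual $U$, so $k$ is resolved by $D\otimes U^*$. Hence $\tor_i^D(N,k)$ lies in degrees $i$ and $i+1$, and its part of degree $i+1$ is the cokernel of $N_0\otimes U_{i+1}^*\to N_1\otimes U_i^*$. The dual of this cokernel is the space of solutions of \eqref{eqs} in $U_i$. Now apply Theorem~\ref{known}(1).
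\end{proof}

We call $\cM$ a {\em tape machine} if $\Gamma$ is complete bipartite on $L=X\sqcup Y$. A {\em configuration} is then a word $\alpha\,e\,\omega$, where $\alpha$ is a word in $X$, $e$ is a state, and $\omega$ is a word in $Y$. Its {\em length} is $|\alpha|+|\omega|$. A configuration has a left side and a right side. Let $\ell$ be the letter next to $e$ on one of these sides. That side is
\begin{itemize}
\item {\em blocked} if there is no such letter, or if $(\ell,e)$ lies in no rule;
\item {\em terminal} if $\{(\ell,e)\}$ is a rule;
\item {\em linked} if $\{(\ell,e),(\ell',e')\}$ is a rule of size $2$. In this case delete $\ell$, replace $e$ by $e'$, and insert $\ell'$ next to $e'$, on the left if $\ell'\in X$ and on the right if $\ell'\in Y$. The link goes to the side of the new configuration that holds $\ell'$.
\end{itemize}
Linking is symmetric, so the configurations of a given length fall into paths and cycles. A {\em run} is a path whose two end sides are terminal. Its {\em width} is the common length of its configurations.

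\begin{lem}\label{runs}
Let $\cM$ be a tape machine without cycles. If $\cM$ has no run, then $Q_\cM$ is Koszul. Otherwise $\lin(Q_\cM)+1$ is the least width of a run.
\end{lem}

\begin{proof}
The pairs of words $(\alpha,\omega)$ index a basis of $U$, and up to sign a letter acts by being added to the appropriate word. The coefficients of a family $(Z_r)$ in $U_i$ therefore correspond to the links and the terminal sides of the configurations of length $i+1$. There is one scalar equation in \eqref{eqs} for each such configuration. It says that the coefficients at its two sides agree up to sign, a blocked side counting as $0$. So a run carries a one-dimensional space of solutions, and any other path carries only the zero solution.
\end{proof}

Next we put the usual computation tableau in a convenient form. Let $\Sigma=\Sigma^\circ\sqcup\{\first,\last\}$ be a finite set, and let $H\subseteq(\Sigma\setminus\{\last\})\times(\Sigma\setminus\{\first\})$ and $V\subseteq\Sigma\times\Sigma$. A {\em tableau} is a word $w_0\cdots w_N$ with $w_0=\first$ and $w_N=\last$, together with an integer $0<n<N$, such that
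\[
(w_i,w_{i+1})\in H\quad(0\le i<N),\qquad (w_i,w_{i+n})\in V\quad(0\le i\le N-n).
\]

\begin{lem}\label{tableau}
From a Turing machine $\TM$ one can compute $\Sigma,H,V$ such that a tableau exists if and only if $\TM$ halts.
\end{lem}

\begin{proof}
We may assume that $\TM$ never moves to the left of its starting cell. Let $K_0,K_1,\dots$ record the first $n-1\ge1$ cells at successive times, with the state attached to the scanned symbol. We let the head disappear if it leaves these cells, and we replace the scanned symbol by $\last$ one step after $\TM$ halts. The word $\first K_0\,\flat\,K_1\,\sharp\,K_2\,\sharp\cdots$ satisfies a recurrence $w_{i+n}=\phi(w_{i-1},w_i,w_{i+1})$, with $\phi$ independent of $n$. Here $\phi$ sends $\first$ to $\flat$, and sends $\flat$ and $\sharp$ to $\sharp$, whatever their neighbors are.

Consider the regular language of words $\first K_0\,\flat\, v\,\last$, where $K_0$ is an initial configuration of any length and $v$ contains none of $\first,\flat,\last$. If such a word satisfies the recurrence for some $0<n<N$, then $w_n=\flat$. So $n=|K_0|+1$, and the word is a prefix of the one above. Thus such a word exists if and only if $\TM$ halts.

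Label each inner symbol by its two neighbors and by the current state of a finite automaton for the language. Membership in the language and consistency of the labels are then expressed by a relation $H$, and the recurrence by a relation $V$.
\end{proof}

\begin{prop}\label{machine}
From $\TM$ one can compute a tape machine $\cM(\TM)$ without cycles that has a run if and only if $\TM$ halts. Every run has width at least $4$.
\end{prop}

\begin{proof}
Take $\Sigma,H,V$ from Lemma~\ref{tableau}. Let $X$ and $Y$ be two copies of the set of {\em cells} $\cell ab$, with upper entry $a\in\Sigma\sqcup\{?,!\}$ and lower entry $b\in\Sigma\sqcup\{\circ\}$. The states are $s,r,f$, and $e_b$ for $b\in\Sigma$. In the following list of rules, a cell to the left of a state lies in $X$ and a cell to its right lies in $Y$.
\[
\begin{array}{rll}
\text{(a)}& \cell\first\first\,s\quad\text{terminal}\\
\text{(b)}& s\,\cell bb\to\cell bb\,s & b\in\Sigma^\circ\\
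\text{(c)}& s\,\cell\last\circ\to r\,\cell\last\last\\
\text{(d)}& \cell ab\,r\to r\,\cell ab & b\in\Sigma^\circ\\
\text{(e)}& \cell a\first\,r\to\cell a\circ\,e_\first\\
\text{(f)}& e_b\,\cell a{b'}\to\cell ab\,e_{b'} & (b,b')\in H,\ (a,b)\ne(\last,\first)\\
\text{(g)}& e_\last\,\cell a\circ\to r\,\cell a\last & a\notin\{\last,!\}\\
\text{(h)}& e_\last\,\cell{!}\circ\to f\,\cell{!}\last\\
\text{(i)}& \cell ab\,f\to f\,\cell ab & b\in\Sigma^\circ,\text{ and } a={?}\text{ or }(b,a)\in V\\
\text{(j)}& \cell a\first\,f\quad\text{terminal} & (\first,a)\in V.
\end{array}
\]
By inspection the rules are disjoint. The arrows enter $s$ and $e_b$ on the left side and leave them on the right side, and they do the opposite for $r$ and $f$. So they orient every path and cycle, and a run goes from (a) to (j).

Number the cells from left to right by positive integers, and regard the state $e_b$ as holding the symbol $b$ halfway between two cells. Add up the positions of the held symbol and of all lower entries other than $\circ$. Rules (b), (d) and (i) preserve this sum, and the other arrows increase it. Those three rules keep the state and move it in a fixed direction. Hence there are no cycles.

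Now follow a run. Rules (a)--(c) leave the same word $w_0\cdots w_N$, with $w_0=\first$ and $w_N=\last$, on both tracks of consecutive cells, which we renumber $0,\dots,N$. Rules (d)--(g) return to the start of the lower copy and shift it one cell to the right, checking $H$ on the way. This happens $n\ge1$ times, the last time with (h) in place of (g). The restriction in (f) keeps $\first$ out of cell $N$, so $n<N$. Finally (i) and (j) check that $(w_i,w_{i+n})\in V$ for $i\le N-n$. Thus we have a tableau, and the width is at least $N+n+1\ge4$. Conversely, a tableau gives the run that starts at
\[
\cell{w_0}{w_0}\,s\,\cell{w_1}{w_1}\cdots\cell{w_{N-1}}{w_{N-1}}\,\cell\last\circ\,\cell{?}\circ^{\,n-1}\cell{!}\circ.\qedhere
\]
\end{proof}

As in \cite{MSS,MS}, we obtain Gorenstein algebras by idealizing a canonical module. We first enlarge the ring so that the resolution of this module is easy to control.

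\begin{lem}\label{gor}
From a block algebra $Q$ with $C\neq\emptyset$ one can compute an Artinian, Gorenstein algebra $\widetilde Q$ of regularity $3$, with structure constants $0$ and $1$, such that $\lin(\widetilde Q)=\lin(Q)$ over every field.
\end{lem}

\begin{proof}
Let $Q'=Q\ltimes k(-1)$, with new variable $z$. For $c\in C$, the ring $N_c=k[c,z]/(c,z)^2$ is a retract of $Q'$. Let $Q''=Q'\ltimes\bigoplus_cN_c(-1)$, and let $h_c$ be the generator of $N_c(-1)$. By Theorem~\ref{known}(1) and (2), $\lin(Q'')=\lin(Q)$. The ring $Q''$ is a block algebra. Its new blocks are the single pairs $\{z,h_c\}$ and $\{h_c,c\}$, and these form a tree on the set of all its variables.

The shifted canonical module $\omega=\operatorname{Hom}_k(Q'',k)(-2)$ has the dual basis, in degrees $0,1,2$. Order the edges $ab$ of the tree so that each edge after the first adds one new vertex. Filter $\omega$ by adjoining the generators $(ab)^*$ in this order. The first one generates a copy of $k[a,b]/(a^2,b^2)$. A later edge $ab$, with new vertex $b$, adds the basis elements $(ab)^*$ and $b^*=a\cdot(ab)^*$, so it gives the quotient $k[a]/(a^2)$. What remains at the end is a sum of copies of $k$ in degree $0$.

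All these cyclic modules are retracts of $Q''$, so $\lin_{Q''}(\omega)\ge\lin(Q'')$. Hence $\widetilde Q=Q''\ltimes\omega(-1)$ has $\lin(\widetilde Q)=\lin(Q)$. It is Gorenstein by \cite[Theorem 3.3.6]{BH}, with socle in degree $3$.
\end{proof}

Applying Lemma~\ref{gor} to $Q_{\cM(\TM)}$ gives our first theorem.

\begin{thm}\label{artinian}
From a Turing machine $\TM$ one can compute a multiplication table, with entries $0$ and $1$, that defines over every field a quadratic, Artinian, Gorenstein algebra of regularity $3$. This algebra is Koszul if and only if $\TM$ does not halt.\qed
\end{thm}

Fix a finite field. Let $f(c)$ be the least number such that every Artinian, Gorenstein algebra $R$ with $h$-vector $(1,c,c,1)$ and $\lin(R)\ge f(c)$ is Koszul. This number is finite, but by Theorem~\ref{artinian} no computable function bounds it.

\section{The Koszul property is undecidable for monomial curves}\label{s4}

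Roos and Sturmfels \cite{RS} and Fr\"oberg and Roos \cite{FR} obtained monomial curves with irrational Poincar\'e series from particular Artinian algebras. We need a construction that applies to a whole class of Artinian algebras and that preserves the Koszul property as well as its failure. The class is the following.

A {\em weighting} of a block algebra is a function $x\colon C\to\Z$ such that $x(c)+x(c')$ has the same value, written $x(\beta)$, for all pairs $\{c,c'\}$ in a block $\beta$. Constant functions are weightings. Let $\var(\beta)$ be the set of variables that occur in $\beta$. We call a block algebra {\em convex} if every variable occurs in some block, every block $\beta$ consists of one pair or of two disjoint pairs, and for every $\beta$:
\begin{itemize}
\item[(C1)] some weighting $x_\beta$ is zero on $\var(\beta)$ and positive on all other variables;
\item[(C2)] every function $\var(\beta)\to\Z$ with equal sums on the pairs of $\beta$ extends to a weighting.
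\end{itemize}
A {\em pattern} on $\beta$ is a function $\var(\beta)\to\{0,1\}$ with sum $1$ on each pair of $\beta$.

\begin{lem}\label{tests}
A convex block algebra has a finite set $\Phi$ of nonnegative weightings with the following properties.
\begin{enumerate}
\item Every nonnegative weighting is a nonnegative rational combination of members of $\Phi$.
\item For each $\beta$, the members of $\Phi$ that vanish on $\var(\beta)$ generate the group of all weightings that vanish there.
\item Every pattern on a block extends to a member of $\Phi$.
\item The set $\Phi$ separates the variables. If $c,c'\in C$ are possibly equal and $\{c,c'\}\notin\beta$, then $x(c)+x(c')\ne x(\beta)$ for some $x\in\Phi$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), the nonnegative weightings span a rational polyhedral cone. For (2) and (3), put $x_\beta$ in $\Phi$, and add large multiples of $x_\beta$ to a basis of the group and to the extensions given by (C2). Then (4) follows. Indeed, choose $\beta$ with $c\in\var(\beta)$ for its first assertion. In both assertions $x_\beta$ works unless $c,c'\in\var(\beta)$, and in that case a pattern works.
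\end{proof}

\begin{prop}\label{convex}
From $\TM$ one can compute a convex, quadratic block algebra that, over every field, is Koszul if and only if $\TM$ does not halt.
\end{prop}

\begin{proof}
First note that every integer function $x$ on the states of $\cM(\TM)$ extends to a weighting. Give $\cell ab$ the weight $x(e_b)-x(r)$ for $b\in\Sigma$, and give $\cell a\circ$ the weight $0$. This balances every rule except (c) and (h). These two are then balanced by changing the weights of the letters $\cell\last\circ$ and $\cell{!}\circ$ of $Y$, which occur in no other rule.

We now double the machine. Replace each letter $\ell$ by two letters $\ell^+,\ell^-$ on the same side, with $\ell^+$ written nearer to the state. A terminal rule $\{(\ell,e)\}$ becomes $\{(\ell^+,e)\}$. A rule $e\,\ell\leftrightarrow j\,e'$, with $\ell\in Y$ and $j\in X$, becomes the two rules that perform
\[
e\,\ell^+\ell^-\leftrightarrow j^-\,p\,\ell^-\leftrightarrow j^-j^+e'.
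\]
A rule $e\,\ell\leftrightarrow e'j$ with $\ell,j\in Y$ has $\ell\ne j$. It becomes the three rules that perform
\[
e\,\ell^+\ell^-\leftrightarrow t\,p\,\ell^-\leftrightarrow t\,p'j^-\leftrightarrow e'j^+j^-.
\]
Rules with both letters in $X$ are treated symmetrically. The states $p,p'$ and the letter $t$ are new for each rule. We discard any state that occurs in no rule.

A run of the old machine doubles to a run of the new one. Conversely, take a configuration of the new machine with an old state. Decode each side by reading complete words $\ell^+\ell^-$ outward from the state for as long as possible, followed by one more letter $\ell$ if the remainder begins with $\ell^+$. A passage from one old state to the next replaces one complete word by another, so it decodes to a link. A terminal side decodes to a terminal side. Every run or cycle contains an old state, so cycles decode to cycles, and runs decode to runs of no greater width. By Lemma~\ref{runs} and Proposition~\ref{machine}, the new block algebra is quadratic, and it is Koszul exactly when $\TM$ does not halt.

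It remains to check (C1) and (C2). Prescribe arbitrary integers on the old states, on the letters $t$, and on one of $\ell^+,\ell^-$ for each $\ell$. We call these variables {\em free}. Extend the values on the old states to a weighting $x_0$ of the old machine, choose an integer $K$, and set $x(\ell^+)+x(\ell^-)=x_0(\ell)+K$. Since the old rules balance, $x$ extends uniquely to the new states as a weighting. There are three kinds of block.

{\em An edge of $\Gamma$.} Both of its letters can be taken to be free, which gives (C2). For (C1), give them weight $0$ and the other free letters weight $1$. Take $K$ large, and then add a large constant to all states.

{\em A middle rule $\{(\ell^-,p),(j^-,p')\}$.} Here $\ell^-$, $j^-$ and $t$ can be taken to be free, and changing $x(t)$ affects only the weights of $p$ and $p'$. This gives (C2). As in the first case, there is a weighting that vanishes on $\ell^-$ and $j^-$ and is positive elsewhere. It has $x(p)=x(p')$, and we increase $x(t)$ until both are $0$.

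{\em A rule containing $(\ell^+,e)$ with $e$ old.} By symmetry let $\ell\in Y$. Unless the rule is terminal, its other element is $(u,p)$, where $u$ is a letter $j^-$ or $t$. Take the letters $y^+$ with $y\in Y$ and $j^-$ with $j\in X$ to be free. Then $e$, $\ell^+$ and $u$ are free, which gives (C2). For (C1), give these three weight $0$. Give the other old states and the other $y^+$ weight $2$, give the remaining free letters weight $1$, and take $K$ large. A new state that shares a rule with $(y^+,e_1)$ has weight at least $x(e_1)+x(y^+)-1$. This is positive unless $(y^+,e_1)=(\ell^+,e)$, in which case the state is $p$ and has weight $0$. Every other new state has weight $x(e_1)+x(j^+)-x(t)$ for some $j\in X$, which is large.
\end{proof}

Next we describe the rings to which our toric rings will degenerate. Let $S$ be a standard graded polynomial ring and fix $m\ge1$. For $b\ge0$ put $V_b=\bigoplus_{j\ge0}S_{b+jm}$, graded by $j$. Then $A=V_0$ is a Veronese ring, so it is Koszul. Each $V_b$ is a linear $A$-module: this is proved in \cite{ABH} for $b<m$, and $V_{b+m}=(V_b)_{\ge1}(1)$. For a graded algebra $Q$ and $a\ge0$, the {\em twist} of $Q$ is the $A$-algebra
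\[
Q\langle a\rangle=\bigoplus_{i\ge0}Q_i\otimes_k V_{ai}(-i),
\]
graded by the second factor. It retracts onto $A$.

\begin{lem}\label{relative}
Let $B=\bigoplus_{i\ge0}B^i$ be a graded algebra with a second grading by $i$. Suppose that $B^0=A$ and that each $B^i(i)$ is a finitely generated linear $A$-module. Let $T(B)=\bigoplus_i\tor^A(B^i,k)$, regarded as an associative algebra graded by $i$. Then $\lin(B)\ge\lin(T(B))$. If $B$ is Koszul, then so is $T(B)$.
\end{lem}

\begin{proof}
The minimal resolution $F$ of $k$ over $A$ is linear, and it is a differential graded algebra \cite[\S6.3]{Av}. Put $D=B\otimes_AF$. The piece $B^i\otimes_A F_h$ lies in internal degrees at least $i+h$, and by hypothesis its homology lies in degree exactly $i+h$. There are no nonzero boundaries in that degree. So the cycles of those degrees form a subalgebra of $D$ isomorphic to $T=T(B)$, and its inclusion is a quasi-isomorphism. Since $A\otimes_B^{\mathbf L}D=F\simeq k$, we get
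\[
A\otimes^{\mathbf L}_Bk\simeq k\otimes_D^{\mathbf L}k\simeq k\otimes_T^{\mathbf L}k.
\]
Here the part of $\tor^T_p(k,k)$ of bidegree $(i,h)$ contributes to $\tor^B_{p+h}(A,k)_{i+h}$. Hence $\lin_B(A)\ge\lin(T)$, and $T$ is Koszul if $A$ is linear over $B$. Finally $\lin(B)=\lin_B(A)$ by Theorem~\ref{known}(2).
\end{proof}

\begin{lem}\label{twists}
If $B$ is the fiber product over $A$ of twists $Q^{(1)}\langle a_1\rangle,\dots,Q^{(n)}\langle a_n\rangle$, then $\lin(B)\ge\min_j\lin(Q^{(j)})$.
\end{lem}

\begin{proof}
We first check that $B_a=\bigoplus_iV_{ai}(-i)=\bigoplus_{i,j}S_{ai+mj}$ is Koszul. Its generators are the monomials of degree $m$ and those of degree $a$. Order them with the first kind before the second, and lexicographically within each kind. The lexicographically least factorization of a monomial in $S_{ai+mj}$ is found by sorting its variables and cutting the result into $j$ pieces of length $m$ followed by $i$ pieces of length $a$. A word in the generators has this form if and only if every two consecutive factors do. So $B_a$ is a PBW algebra, and hence Koszul \cite[Chapter 4]{PP}.

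By Lemma~\ref{relative}, $T(B_a)$ is Koszul. The algebra $T(B)$ is the fiber product over $k$ of the algebras $Q^{(j)}\#T(B_{a_j})$. The claim now follows from Lemma~\ref{segre}, Theorem~\ref{known}(3) and Lemma~\ref{relative}.
\end{proof}

Let $R=\bigoplus_{g\in G}M_g$ be a graded algebra with a second grading by a finite abelian group $G$, and with $M_0=A$. Let $\nu\colon G\to\N$ satisfy $\nu(0)=0$ and $\nu(g+h)\le\nu(g)+\nu(h)$. Then $\nu$ defines an increasing filtration of $R$. The associated graded ring $R^\nu$ is obtained from $R$ by setting $M_gM_h=0$ whenever the inequality is strict.

\begin{prop}\label{transfer}
Let $Q$ be a graded algebra, and suppose that
\begin{enumerate}
\item $R^\nu$ is the fiber product over $A$ of a twist of $Q$ and finitely many twists of Koszul algebras;
\item $R/J\cong Q$ for an ideal $J$ that is homogeneous for both gradings, and $R^\nu/J$ is a retract of $R^\nu$.
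\end{enumerate}
Then $\lin(R)=\lin(Q)$.
\end{prop}

\begin{proof}
Put $s=\lin(Q)$. By Lemma~\ref{twists} we have $\lin(R^\nu)\ge s$, and so $\lin_{R^\nu}(R^\nu/J)\ge s$ by Theorem~\ref{known}(2). The spectral sequence of the filtered bar complex shows that graded Betti numbers can only increase on passing to associated graded objects. Hence $\lin(R)\ge s$ and $\lin_R(Q)\ge s$.

Suppose that $s$ is finite, and consider the change of rings spectral sequence
\[
E^2_{p,q}=\tor_p^Q(k,k)\otimes_k\tor_q^R(Q,k)\ \Longrightarrow\ \tor^R_{p+q}(k,k).
\]
The term $E^2_{s+1,0}$ has a nonzero element of internal degree greater than $s+1$. The terms with $p+q=s$ lie in internal degree $s$, so this element survives. Thus $\lin(R)=s$.
\end{proof}

\begin{thm}\label{curves}
From a convex block algebra $Q$ one can compute integers $0=a_0<\dots<a_n=d$ such that, over every field, the ring $R=k[s^{d-a_i}t^{a_i}:0\le i\le n]$ is Cohen--Macaulay and $\lin(R)=\lin(Q)$.

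In particular, over any fixed field, the Koszul property is undecidable for arithmetically Cohen--Macaulay monomial curves defined by quadrics.
\end{thm}

\begin{proof}
By Lemma~\ref{tests}(4), a general weighting $x$ is injective and satisfies $x(c)+x(c')=x(\beta)$ only when $\{c,c'\}\in\beta$. Take a large integer $q$, and add a constant to $x$ so that all its values lie in $(0.7q,0.8q)$. Put $d=3q$, and let the $a_i$ be the integers in
\[
\{0,3q\}\ \cup\ \{x(c)\mid c\in C\}\ \cup\ \bigl([q,2q]\setminus\{x(\beta)\mid\beta\in\cB\}\bigr).
\]
Let $S=k[s^q,t^q]$ and $m=3$. We describe a monomial by its degree in $R$ and its exponent of $t$, and we grade by the class of this exponent in $G=\Z/q$. Each nonzero class $g$ has one representative $y\in(q,2q)$. Define an $A$-module $M_g$ as follows.
\begin{itemize}
\item If $y=x(\beta)$, then $M_g\cong V_2(-2)$ is generated in degree $2$ by the exponents $y,y+q,y+2q$. Put $\nu(g)=10$.
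\item If $y=x(c)+q$, then $M_g\cong V_1(-1)$ is generated in degree $1$ by the exponents $y-q,y$. Put $\nu(g)=5$.
\item Otherwise $M_g\cong V_0(-1)$ is generated in degree $1$ by the exponent $y$. Put $\nu(g)=7$.
\end{itemize}
In degree $j$, the exponents in these modules lie in $(0.7q,(3j-1)q)$. For $j\ge2$, every integer in $(q,(3j-2)q)$ occurs in $A\oplus\bigoplus_{g\ne0} M_g$. So this sum is a ring. It is generated by $R_1$, and hence it is $R$. It is Cohen--Macaulay because $V_0,V_1,V_2$ are summands of the $A$-module $S$.

For nonzero $g$ and $h$ we have $\nu(g+h)\le10\le\nu(g)+\nu(h)$. Equality holds throughout exactly when $g,h$ are the classes of $x(c),x(c')$ for a pair $\{c,c'\}$ in a block. So $R^\nu$ is the fiber product of $Q\langle1\rangle$ and copies of $(k[z]/(z^2))\langle0\rangle$.

Let $Z$ consist of $1$, the monomials of degree $1$ with exponent $x(c)$, and those of degree $2$ with exponent $x(\beta)$. The number $x(\beta)$ is less than $1.6q$ and is not one of the $a_i$. So it is a sum of two of the $a_i$ only through the pairs of $\beta$. Hence the monomials outside $Z$ span an ideal $J$ with $R/J\cong Q$. The span of $Z$ is a subalgebra of $R^\nu$ complementary to $J$, so Proposition~\ref{transfer} applies. The last assertion follows from Proposition~\ref{convex}.
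\end{proof}

\section{The Koszul property is undecidable for reflexive simplices and smooth curves}\label{s5}

The curves of Theorem~\ref{curves} are singular, and one might hope that normal rings behave better. Individual quadratic, non-Koszul examples are known. Ohsugi and Hibi \cite{OH} found a normal toric ring, Matsuda \cite{Mat} found Gorenstein ones, and Sturmfels \cite{St} found a smooth, projectively normal curve. We show that in all these classes the problem is as hard as the halting problem.

For a lattice polytope $\Delta$, let $k[\Delta]$ be the monoid algebra of all lattice points in the cone over $\Delta$. It is normal and Cohen--Macaulay, and its canonical module is spanned by the interior lattice points \cite[Theorem 6.3.5]{BH}. The polytope is {\em reflexive} if this module is generated by one element of degree $1$, and then $k[\Delta]$ is Gorenstein.

\begin{thm}\label{simplex}
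From a convex block algebra $Q$ one can compute a reflexive simplex $\Delta$ such that, over every field, $k[\Delta]$ is standard graded and $\lin(k[\Delta])=\lin(Q)$.

In particular, over any fixed field, the Koszul property is undecidable for quadratic, normal, Gorenstein toric rings.
\end{thm}

\begin{proof}
We build a linear code $G$ over a finite field, and use it to refine the lattice of a dilated standard simplex.

{\em Step 1: the code.} Take $\Phi$ as in Lemma~\ref{tests}. Let $q$ be an odd prime that is larger than twice every value of every member of $\Phi$. We identify $\F_q$ with $\{0,\dots,q-1\}$, and we compare $\F_q$-valued functions pointwise.

Let $\Omega_0$ be the finite set of nonnegative weightings $x$ with $x(\beta)\le q-1$ for all $\beta$. It contains $0$, the set $\Phi$, and the constant weighting $x_*=(q-1)/2$. Each variable and each block is a function on $\Omega_0$. Let $G_0$ be the $\F_q$-span of the variables and the constant function $1$. By Lemma~\ref{tests}(4), the variables are distinct in $G_0$, and $c+c'=\beta$ in $G_0$ only if $\{c,c'\}\in\beta$. In particular the blocks are distinct.

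Call $\rho\in G_0$ {\em heavy} if $\rho(x_*)=q-1$. Blocks are heavy, and variables are not. Let $\cH$ be the set of heavy elements that are not blocks, and put
\[
\Omega=\{(x,(w_\rho)_{\rho\in\cH})\mid x\in\Omega_0,\ w_\rho\in\Z,\ 0\le w_\rho\le\rho(x)\}.
\]
Let $G$ be the space of $\F_q$-valued functions on $\Omega$ spanned by $G_0$ and the $w_\rho$, and put $w'_\rho=\rho-w_\rho$. Over $x_*$ the $w_\rho$ take all values independently, so they are linearly independent modulo $G_0$. The relations $w_\rho+w'_\rho=\rho$, and $c+c'=\beta$ for $\{c,c'\}\in\beta$, hold between integer-valued functions and not only modulo $q$.

{\em Step 2: if $g\in G$ and $g\le\beta$, then $g\in\{0,\beta\}\cup\var(\beta)$.} Suppose first that $g\in G_0$. Then $g(0)=0$, so $g$ is the restriction of an additive function on the group of all weightings. By Lemma~\ref{tests}(2), $g(x)$ depends only on the restriction of $x$ to $\var(\beta)$. By Lemma~\ref{tests}(3), $g$ takes the value $0$ or $1$ on each pattern. If $\beta$ has one pair, the claim follows at once. If its pairs are $\{a,b\}$ and $\{c,d\}$, write $g=i\beta+ja+j'c$. Then $i$, $i+j$, $i+j'$ and $i+j+j'$ all lie in $\{0,1\}\subset\F_q$. As $q$ is odd, this forces $j=0$ or $j'=0$, and so $g$ is one of $0,\beta,a,b,c,d$.

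Suppose now that some $w_\rho$ occurs in $g$ with a nonzero coefficient. Then $g$ takes at least $\rho(x)+1$ different values over each $x\in\Omega_0$. All of them are at most $\beta(x)$, so $\rho\le\beta$. Since $\rho$ is heavy, the first case gives $\rho=\beta$. This contradicts $\rho\in\cH$.

{\em Step 3: degrees.} For a function $\mu\colon\Omega_0\to\Z_{>0}$ and $g\in G$, put
\[
|g|=\sum_{(x,w)\in\Omega}\mu(x)\,g(x,w)\in\N.
\]
By symmetry $|w_\rho|=|w'_\rho|=|\rho|/2$. We can also arrange that $|c|$ has the same value $d$ for all variables. Indeed, for $\mu=1$ the function $c\mapsto|c|$ is a weighting. Subtracting it from a large constant gives a nonnegative weighting. By Lemma~\ref{tests}(1), we can add the latter by increasing $\mu$ on $\Phi$ by rational amounts, and then we clear denominators.

Now increase $\mu(x_*)$, which keeps the numbers $|c|$ equal to one another. Put $K=\mu(x_*)q^{\#\cH}$. Then $|g|=K\bar g+O(1)$, where $\bar g$ is the mean of $g$ over the fiber of $x_*$. This mean is $g(x_*)$ if $g\in G_0$, and $(q-1)/2$ otherwise. So it is $q-1$ for heavy elements and at most $q-2$ for all others. Take $K$ large and put $m=\lfloor K(q-\frac32)\rfloor$. Then
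\begin{equation}\label{degrees}
m<|g|\le 2m\ \text{ for heavy } g,\qquad 0<|g|<m\ \text{ for all other } g\ne0.
\end{equation}

{\em Step 4: the simplex.} Let the index set $I$ consist of $q\mu(x)$ copies of each $(x,w)\in\Omega$, together with $m-|1|$ extra indices. There is at least one extra index, because the constant function $1$ is not heavy. Regard $g\in G$ as an integer vector on $I$ that is zero at the extra indices. The coordinates of $g/q$ then add up to $|g|$.

Let $\Lambda$ be the lattice of those vectors $g/q+v$, with $g\in G$ and $v\in\Z^I$, whose coordinate sum is divisible by $m$. Grade $\Lambda$ by this sum divided by $m$. Let $\Delta$ be the simplex whose vertices are $m$ times the unit vectors, and put $R=k[\Delta]$.

Let $\sigma$ be the vector with entry $1$ at the extra indices and $1/q$ elsewhere. It lies in $\Lambda$ and has degree $1$. Every vector of $\Lambda$ with positive entries is at least $\sigma$. Hence $\Delta$ is reflexive.

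Let $S=k[z_i\mid i\in I]$. Then
\[
R=\bigoplus_{g\in G}M_g,\qquad M_g=z^{g/q}\bigoplus_jS_{jm-|g|}.
\]
By \eqref{degrees}, $M_g\cong V_{2m-|g|}(-2)$ for heavy $g$, and $M_g\cong V_{m-|g|}(-1)$ for all other $g\ne0$.

{\em Step 5: the degeneration.} For $\rho\in\cH$, $c\in C$ and $\beta\in\cB$, put
\[
\nu(w_\rho)=\nu(w'_\rho)=4,\qquad \nu(c)=5,\qquad \nu(\rho)=8,\qquad \nu(\beta)=10,
\]
and put $\nu=7$ on all other nonzero elements of $G$. Suppose that $g,h\ne0$ and $\nu(g+h)\ge\nu(g)+\nu(h)$. Then $g+h$ is heavy, so it lies in $G_0$, and each of $\nu(g),\nu(h)$ is $4$ or $5$. By the independence of the $w_\rho$, and since $q$ is odd, there are only two possibilities. Either $\{g,h\}=\{w_\rho,w'_\rho\}$, or $g$ and $h$ are variables whose sum is a block, in which case they form a pair of that block. In both cases equality holds and $z^{g/q}z^{h/q}=z^{(g+h)/q}$.

So $\nu$ is subadditive, and $R^\nu$ is the fiber product over $A$ of the following rings: $Q\langle m-d\rangle$; a twist of $k[w,w']/(w^2,w'^2)$ for each $\rho\in\cH$; and a twist of $k[w]/(w^2)$ for each $g$ with $\nu(g)=7$.

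Fix a variable $z_0$ with an extra index. Let $Z$ consist of $1$ and the monomials
\[
\hat c=z^{c/q}z_0^{m-d}\quad(c\in C),\qquad \hat\beta=z^{\beta/q}z_0^{2m-2d}\quad(\beta\in\cB).
\]
A monomial of $R_1$ that divides $\hat\beta$ has the form $z^{g/q}z_0^j$ with $g\le\beta$, and its cofactor lies in $M_{\beta-g}$. Since $M_\beta$ is zero in degree $1$, Step 2 shows that the two factors are $\hat c$ and $\hat c'$ for a pair of $\beta$. Hence the monomials outside $Z$ span an ideal $J$ with $R/J\cong Q$. The span of $Z$ is a subalgebra of $R^\nu$ complementary to $J$.

Proposition~\ref{transfer} now gives $\lin(R)=\lin(Q)\ge1$. Each choice above can be made by linear programming, integer linear algebra or a terminating search, and none depends on $k$. The last assertion follows from Proposition~\ref{convex}.
\end{proof}

\begin{cor}\label{smooth}
From a Turing machine $\TM$ one can compute quadrics over $\Q$ that generate the ideal of a smooth, projectively normal, arithmetically Gorenstein curve, whose coordinate ring is Koszul if and only if $\TM$ does not halt.
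\end{cor}

\begin{proof}
Let $\Delta$ be the simplex attached to $\TM$. The variety $\operatorname{Proj}\Q[\Delta]$ is normal, so by Bertini's theorem a general linear section of dimension $1$ is smooth. We find such a section by trying rational linear forms in turn. These forms are a regular sequence. So the quotient ring is Gorenstein of dimension $2$ with an isolated singularity, and hence is a normal domain. Now apply Theorem~\ref{known}(4).
\end{proof}

Recall that an algebra is {\em LG-quadratic} if it is the quotient, by a regular sequence of linear forms, of an algebra that has a Gr\"obner basis of quadrics in some coordinates. Such algebras are Koszul. Conca \cite{Co} showed that the converse fails, using a ring that is not Cohen--Macaulay.

\begin{cor}\label{LG}
There is a reflexive simplex $\Delta$ such that $k[\Delta]$ is Koszul for every field $k$, but is not LG-quadratic over $\overline\Q$ or over any $\overline\F_p$.
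\end{cor}

\begin{proof}
The LG-quadratic algebras over these fields can be listed by an algorithm. If the corollary were false, we could decide whether $\TM$ halts by running it while searching this list for the ring of its simplex.
\end{proof}

The same proof applies to any other sufficient condition that has finite, checkable certificates, such as the existence of a finite Koszul filtration. Our simplices are singular and have unbounded dimension, so the method says nothing about smooth polytopes or about normal polytopes of a fixed dimension.

\section{A toric ring whose Koszul property depends on the characteristic}\label{s6}

A standard graded toric ring is Koszul over $k$ if and only if all intervals in its monoid are Cohen--Macaulay over $k$; see Peeva, Reiner and Sturmfels \cite{PRS}, who study shellings of these intervals. Shellings and toric Gr\"obner bases do not depend on the field. We know of no earlier example in which the Koszul property itself does. We obtain one from a machine modeled on a M\"obius band.

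\begin{thm}\label{char}
There is a reflexive simplex $\Delta$ such that $k[\Delta]$ is quadratic for every field $k$, and is Koszul if and only if $\operatorname{char}k\ne2$. There is also an arithmetically Cohen--Macaulay monomial curve with these properties.
\end{thm}

\begin{proof}
Indices are taken in $\Z/5$. Let $\Gamma$ have the letters $u_i,v_i$ and the edges $v_iv_{i+1}$, $u_iv_i$ and $u_iv_{i+2}$. It is triangle-free. Let $\cM$ have the states $e_i,f_i$ and the rules
\[
\{(u_i,e_i),(u_{i-1},f_{i-1})\},\qquad \{(v_i,e_i),(v_{i+2},f_i)\}.
\]
Write $A_i$ and $B_i$ for the unknowns attached to these rules. The system \eqref{eqs} reads
\[
u_iA_i+v_iB_i=0,\qquad v_{i+2}B_i+u_iA_{i+1}=0.
\]
The algebra $U$ has a basis of words up to commutation along edges \cite{Fr}. So the letters are nonzerodivisors, and $\ell U\cap\ell'U=\ell\ell'U$ for each edge $\ell\ell'$. The two equations that involve $A_i$ therefore give $A_i\in v_iU\cap v_{i+1}U$, say $A_i=v_iv_{i+1}W_i$. The first equation then says that $B_i=u_iv_{i+1}W_i$, and the second says that $W_{i+1}=-W_i$. Since $5$ is odd, there is a nonzero solution exactly in characteristic $2$, and the first one has degree $2$. By Lemma~\ref{system}, $\lin(Q_\cM)$ is $2$ in characteristic $2$ and $\infty$ otherwise.

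By Theorems~\ref{curves} and~\ref{simplex}, it remains to see that $Q_\cM$ is convex. Any integer weights on the letters, together with an integer $K$, give a weighting with
\[
x(e_i)=K-x(u_i)-x(v_i)-x(v_{i+1}),\qquad x(f_i)=K-x(u_i)-x(v_{i+1})-x(v_{i+2}).
\]
This gives (C2) for all blocks, and it gives (C1) for the edges when $K$ is large.

The ten triples of letters in these formulas triangulate a M\"obius band. The triples of the two states in a rule share two letters, and no other triple contains both of them. Give these two letters weight $3$, the two letters of the rule weight $0$, and all other letters weight $1$, and take $K=6$. This gives (C1) for the rule.
\end{proof}

Thus the monoid of $\Delta$ has an interval that is Cohen--Macaulay over $\Q$ but not over $\F_2$. That interval is not shellable, although $\Q[\Delta]$ is Koszul, normal and Gorenstein.

\end{document}
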